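\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb Q}\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}
\newcommand{\Qb}{\overline{\mathbb Q}}\newcommand{\TT}{\mathbb T}
\newcommand{\cH}{\mathcal H}\newcommand{\cL}{\mathcal L}\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}\newcommand{\cQ}{\mathcal Q}\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}\newcommand{\dd}{\mathfrak d}\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\SL}{SL}\DeclareMathOperator{\PGL}{PGL}
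\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Ind}{Ind}\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Nm}{Nm}\DeclareMathOperator{\Fr}{Fr}\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Algebraicity of almost totally complex points]{Algebraicity of almost totally complex points on elliptic curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F/F_0$ be a quadratic extension of totally real fields. Guitart, Rotger and Zhao attached a complex point to an elliptic $F_0$-curve $E/F$ and an almost totally complex extension $M/F$. Assuming Darmon's conjecture on ATR points, they showed that it is defined over $M$ and related it to a central derivative. We prove rationality and a Gross--Zagier criterion without that conjecture whenever $E$ satisfies the Jacquet--Langlands hypothesis, in particular for every square-free conductor other than $(1)$. The proof applies to archimedean Darmon points for every character whose induced representation is irreducible and splits over a totally real field. For curves of any conductor, including $(1)$, and $F_0\ne\Q$, we also compare these points with G\"artner's.
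\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $A$ be a modular abelian variety over a totally real field $k$. Let $K/k$ be a quadratic extension, and $\chi$ a character of $K$ for which $L(A/K,\chi,s)$ is self-dual with sign $-1$. The conjecture of Birch and Swinnerton-Dyer predicts a point of infinite order in the $\chi$-part of $A(K^{\mathrm{ab}})$. If $K$ has a complex place, Darmon \cite{Da} and G\"artner \cite{Ga} propose a candidate $P_\chi$, obtained by integration on a Hilbert or quaternionic modular variety. They expect that:
\begin{enumerate}
\item[(SH1)] $P_\chi$ is algebraic;
\item[(SH2)] $P_\chi$ has infinite order exactly when $L'(A/K,\chi,1)\neq0$;
\item[(SH3)] the Galois action on $P_\chi$ obeys a reciprocity law.
\end{enumerate}
The literature on these questions may be divided as follows.
\begin{enumerate}
\item[a)] For a CM extension $K/k$, the point $P_\chi$ is a Heegner point and all three statements are theorems \cite{GZ,YZZ}.
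\item[b)] For the $p$-adic variant of the construction over real quadratic fields, rationality is known for genus characters \cite{BD,LV}.
\item[c)] For archimedean points with $K$ not CM, there is numerical evidence \cite{DL} when $K$ is almost totally real (ATR), that is, has a single complex place. The construction has been generalized \cite{GMM}, and cases of the underlying period conjecture have been proved \cite{GMo}. We know of no published proof of (SH1) or (SH2) in this setting.
\end{enumerate}

Now let $F/F_0$ be a quadratic extension of totally real fields, and let $E/F$ be an elliptic curve which is $F$-isogenous to its conjugate. Let $M/F$ be a quadratic extension with exactly two real places (an ATC extension), with character $\chi_M$. Darmon, Rotger and Zhao \cite{DRZ} observed, for $F_0=\Q$, that $\Ind_F^{F_0}\chi_M$ is also induced from a character $\chi$ of an imaginary quadratic field $K$. They used this to construct points of $E(M)$ from Heegner points; see also \cite{GMa}.

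For general $F_0$ the field $K$ is ATR. Guitart, Rotger and Zhao \cite{GRZ} form the Darmon point $P_\chi$ on $A=\operatorname{Res}_{F/F_0}E$, assumed modular, and project
\[
P_{A,M}=P_\chi+\overline{P_\chi}
\]
to a point $P_M$ of $E$. Their main result \cite[Theorem 3.9]{GRZ} derives the rationality of $P_M$ and a non-vanishing criterion from (SH1)--(SH3) for $K/F_0$. Here $\chi$ is not a genus character, since its induced representation is irreducible.

We remove the conjecture from that result under the usual Jacquet--Langlands hypothesis. As $[F:\Q]$ is even, this hypothesis reads:
\begin{enumerate}
\item[(JL)] the automorphic representation of $E/F$ is square-integrable at some finite place.
\end{enumerate}
It holds if $E$ has a prime of multiplicative reduction. Points are understood to be formed with test vectors, such as the newforms used in \cite{GRZ}; see \S\ref{ss:points}.

\begin{thmA}
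Suppose that {\rm(JL)} holds and that $L(E/F,\chi_M,s)$ has sign $-1$. Then, up to torsion, $P_{A,M}$ is defined over $M$. It has infinite order if and only if $L'(E/F,\chi_M,1)\ne0$. In that case a suitable projection $A\to E$ over $F$ takes it to a point of infinite order.
\end{thmA}

The criterion in \cite{GRZ} is phrased with $L'(E/M,1)=L(E/F,1)L'(E/F,\chi_M,1)$, and the two agree when $L(E/F,1)\neq0$. Theorem A is a case of Theorem \ref{thm:main}, which proves (SH1) and (SH2) for abelian varieties of any dimension, with no condition on class numbers, on the nebentypus, or on the signature of $K$ away from the distinguished place. It covers, for example, ring class characters of order four whose square cuts out $KF$.

The second result needs no hypothesis on the reduction of $E$. Write $\iota$ for the generator of $\operatorname{Gal}(F/F_0)$. Let $P_M^{\mathrm{Gar}}$ be G\"artner's point for $M/F$, taken at the $\iota$-conjugate of the real place of $F$ that splits in $M$.

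\begin{thmB}
Let $F_0\ne\Q$, and let $L(E/F,s)$ and $L(E/M,s)$ have signs $+1$ and $-1$. Then $P_M^{\mathrm{Gar}}$ is the image of $P_\chi-\overline{P_\chi}$ under an element of $\Hom_F(A,E^\iota)\otimes\Qb$. It has infinite order if and only if $P_\chi-\overline{P_\chi}$ does and $L(E/F,1)\ne0$.
\end{thmB}

Under the hypotheses of \cite[Theorem 3.9]{GRZ}, this gives (SH1) and (SH2) for $P_M^{\mathrm{Gar}}$ too. It also gives the proportionality predicted in \cite[Conjecture 3.13]{GRZ}, without the value of the constant (Corollary \ref{cor:gar}).

Two things are not proved here. First, we do not obtain unconditional algebraicity when (JL) fails, because there is then no Shimura curve over $F$ to compare with. This includes conductor $(1)$, which is the case of the numerical example of \cite{GRZ}, and is forced by the convention of that paper that the nebentypus be primitive. For such curves our improvement is Theorem B. Second, we determine the action of $\operatorname{Gal}(\Qb/F)$ on $P_\chi$, but not the finer law (SH3).

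The method is to integrate the Kudla--Millson theta form over a chain bounded by a Darmon cycle. The result is a non-holomorphic modular form whose holomorphic part has rational coefficients. Its antiholomorphic derivative is governed by a two-dimensional Artin representation of an auxiliary ATR field. This representation is dihedral in more than one way, so two different Darmon cycles produce the same derivative. The two integrals then differ by a holomorphic form with rational coefficients, and the two points agree up to torsion. Two such steps lead from $P_\chi$ to a Heegner point over $F$.

Integrals of theta forms over chains were studied by Funke and Kudla \cite{FK}, and related to linking numbers by Christensen \cite{Ch}. The unfolding along tori is the seesaw argument used by Branchereau \cite{Br2}. Comparing theta series from different quadratic fields is an idea that goes back to Hecke.

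\section{Darmon points on modular abelian varieties}

\subsection{Root numbers and $L$-functions}
We fix $\Qb\subset\C$. All Hecke characters have finite order and are identified with Galois characters. We write $\eta_K$ for the character of a quadratic \'etale algebra $K/k$, and $k_\eta$ for the algebra attached to $\eta$. A hat denotes finite ad\`eles.

Let $k$ be totally real. A \emph{weight two representation} is the unitary cuspidal representation $\pi$ of $\GL_2$ over $k$ generated by a Hilbert newform of parallel weight $2$. Its central character $\omega$ is even at all real places. We write $\pi_K$ for its base change, $\pi^B$ for its Jacquet--Langlands transfer, and $L(\pi)$, $L'(\pi)$, $\varepsilon(\pi)$ for the central value, central derivative and root number.

If $\omega=1$ and $\eta^2=1$, put $\delta_p(\eta)=\varepsilon(\pi_p\otimes\eta_p)\eta_p(-1)$. This sign is $1$ when $\pi_p$ is unramified, and
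\begin{equation}\label{eq:sign}
\varepsilon(\pi\otimes\eta)=(-1)^{[k:\Q]}\prod_{p\nmid\infty}\delta_p(\eta)\prod_{v\mid\infty}\eta_v(-1).
\end{equation}
We use the following known results. In the first two, $K/k$ is a quadratic field extension and $\chi$ is a character of $K$ with $\chi|_k=\omega^{-1}$.
\begin{enumerate}
\item[(T)] \cite{Tu,Sa} For each finite $p$ there is exactly one quaternion algebra $B_p\supset K_p$ with $\Hom_{K_p^\times}(\pi_p^B\otimes\chi_p,\C)\neq0$, and this space is a line. The algebra is split if $\pi_p$ is unramified. The number of ramified $B_p$ plus the number of complex places of $K$ is even exactly when $\varepsilon(\pi_K\otimes\chi)=1$. If $\omega=1$, $K=k_{\eta\eta'}$ and $\chi=\eta\circ\Nm$, the Hasse invariant of $B_p$ is $\delta_p(\eta)\delta_p(\eta')$.
\item[(W)] \cite{Wa1} Suppose $B/k$ has these localizations, and its ramified real places are those where $K$ is complex. The period against $(K^\times,\chi)$ is non-zero on $\pi^B$ if and only if $L(\pi_K\otimes\chi)\ne0$.
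\item[(N)] \cite{FrH,Wa2} If $\omega=1$ and $\eta_0$ is quadratic with $\varepsilon(\pi\otimes\eta_0)=1$, then $L(\pi\otimes\eta)\neq0$ for infinitely many quadratic $\eta$ agreeing with $\eta_0$ at any given finite set of places. If $\pi_p$ is square-integrable, then $\delta_p$ takes both values.
\end{enumerate}

\subsection{The Abel--Jacobi pairing}\label{ss:AJ}
Let $B/k$ be a quaternion algebra split at $n\geq1$ real places. For a small compact open subgroup $U$, put
\[
X=B^\times\backslash(\C\smallsetminus\R)^n\times\hat B^\times/U .
\]
Conjugating the coordinate at a place $v$ gives an orientation-reversing involution $\Fr_v$ of $X$. Let $\cH_\Q$ be the space of real cuspidal harmonic $n$-forms, of any level, with rational periods. The word cuspidal always excludes one-dimensional representations.

By \cite{MS,Ha}, cuspidal harmonic forms inject into $H^n(X,\C)$, the space $\cH_\Q$ is a rational structure on them, and
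\[
\cH:=\cH_\Q\otimes\Qb=\bigoplus_{\pi,\ \epsilon\in\{\pm1\}^n}\cH(\pi)^\epsilon .
\]
Here $\Fr_v$ acts on $\cH(\pi)^\epsilon$ by $\epsilon_v$, and $\cH(\pi)^\epsilon$ is a model over $\Qb$ of the finite part of $\pi^B$. In degrees other than $n$, all systems of Hecke eigenvalues are Eisenstein.

Chains are compact. When chains or forms have coefficients in $\Qb$, we extend integration $\Qb$-bilinearly, so that \emph{integrals lie in $\C\otimes_\Q\Qb$}. Put
\[
\TT=(\R/\Q)\otimes_\Q\Qb .
\]
Let $Z$ be an $(n-1)$-cycle and $\alpha\in\cH$. Choose a Hecke operator $t$ at good primes that fixes $\alpha$ and kills $H^{n-1}(X,\Qb)$. Choose a chain $C$ with $\partial C=t_*Z$, and set
\[
\langle Z,\alpha\rangle=\int_C\alpha\in\TT .
\]
This is independent of $C$. It is also independent of $t$, as one sees by comparing $t$ and $t'$ with $tt'$. The same definition applies to products of such manifolds, and to finite quotients of their disjoint unions by central translations. The pairing is compatible with these quotient maps, with change of level, with $\hat B^\times$ and with the $\Fr_v$.

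\subsection{Darmon points}\label{ss:points}
Let $K\subset B$ and $\chi$ be as above. At each split real place, $K$ determines a point of the upper half-plane if it is complex there, and a geodesic if it is real. Let $O$ be their product. Let $K_+^\times$ be the group of elements positive at all real places. For a small compact open $U_K\subset U\cap\hat K^\times$, put
\begin{equation}\label{eq:Z}
Z(K,\chi)=\sum_{a\in K_+^\times\backslash\hat K^\times/U_K}\chi(a)\,\bigl[(K_+^\times\cap U_K)\backslash O,\ a\bigr].
\end{equation}
This is a compact cycle. Shrinking $U_K$ multiplies it by a positive integer, and we normalize it compatibly with levels. Translation by $a\in\hat K^\times$ multiplies it by $\chi(a)^{-1}$. If $K$ is real at $v$, then $\Fr_v$ multiplies it by $\beta_v:=\chi_v(-1,1)$: apply an element of $K^\times$ that is negative at just one place, lying over $v$.

Fix a place $v_1$ at which $K$ is complex. Consider the algebras $B\supset K$ whose split real places are $v_1$ and the places where $K$ is real. For these, $Z(K,\chi)$ has dimension $n-1$. Define the $\Qb$-subspace
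\[
\cP^\pm_{v_1}(\pi,K,\chi)=\operatorname{span}\bigl\{\langle Z(K,\chi),\alpha\rangle:\ \alpha\in\cH(\pi)^{\pm,\beta}\bigr\}\subset\TT,
\]
where $\pm$ is the sign at $v_1$, and $B$ and the embedding of $K$ vary. By (T), only one $B$ can contribute, and it exists exactly when $\varepsilon(\pi_K\otimes\chi)=-1$. For this $B$, we call $\alpha$ a \emph{test vector} if the product of the local functionals in (T) does not kill it.

\begin{lemma}\label{lem:basic}
\begin{enumerate}
\item The space $\cP^\pm_{v_1}(\pi,K,\chi)$ is spanned by $\langle Z(K,\chi),\alpha\rangle$ for any one test vector $\alpha\in\cH(\pi)^{\pm,\beta}$.
\item It is unchanged if $\chi$ is replaced by its conjugate over $k$. For every character $\mu$ of $k$, it equals $\cP_{v_1}^{\pm\mu_{v_1}(-1)}(\pi\otimes\mu^{-1},K,\chi\cdot\mu\circ\Nm)$.
\item Suppose instead that $K$ is real at every split real place of $B$. Then integration over the $n$-cycle $Z(K,\chi)$ is a map $\cH(\pi)\to\Qb$. It is non-zero if and only if $B$ has the localizations in {\rm(T)} and $L(\pi_K\otimes\chi)\ne0$.
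\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) follows from (T) and the Skolem--Noether theorem. For (2), compose the embedding with the conjugation of $K$, or multiply forms by the locally constant function $\mu^{-1}\circ\mathrm{nr}$. Part (3) is (T) and (W), since at a split real place the local functional takes a non-zero Gamma value on the weight two vector of sign $\beta_v$.
\end{proof}

Let $A/k$ be an abelian variety attached to $\pi$, with its action of the Hecke field $\Q_\pi\subset\Qb$, and embed $k$ in $\C$ by $v_1$. The $\pi$-eigenplane of $H^1(A(\C),\Qb)$ has a basis $e^+,e^-$ of eigenvectors for complex conjugation, which we regard as invariant forms. For a field $k\subset k'\subset\C$, put $A(k')_\pi=(A(k')\otimes\Q)\otimes_{\Q_\pi}\Qb$. The \emph{coordinates} $\int_0^Pe^+$ and $\int_0^Pe^-$ identify $A(\C)_\pi$ with $\TT^2$. Complex conjugation changes the sign of the second coordinate.

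\begin{definition}\label{def:P}
The \emph{Darmon point} attached to a pair $\alpha^\pm\in\cH(\pi)^{\pm,\beta}$ is the point $P_\chi\in A(\C)_\pi$ with coordinates $\langle Z(K,\chi),\alpha^\pm\rangle$.
\end{definition}

\begin{remark}
The definitions in \cite{Da,Ga,GRZ} use the isogeny predicted by Oda and Yoshida. It identifies the relevant rational homology of $X$ with that of $A$, compatibly with $\Q_\pi$ and with complex conjugation. The resulting point is that of Definition \ref{def:P}, with $\alpha^\pm$ particular multiples of the two sign components of the newform. Our results hold for all $\alpha^\pm$, so they do not need that conjecture.

In \cite{GRZ}, the algebra $B$ is split, the primes dividing the level split in $K$, and $\chi$ is unramified at one of the two primes over each of them. The newform is then a test vector for a suitably oriented optimal embedding, with the conductor prescribed there. Indeed, at primes dividing the level the local functional is the Hecke integral, whose value is an Euler factor. At the other primes one applies \cite{GP}, \cite[Proposition 3.7]{CST}.
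\end{remark}

\section{A transfer principle for Darmon cycles}

\subsection{Statement}\label{ss:statement}
Let $\pi$ be a weight two representation over $k$. Let $\varrho:G_k\to\mathrm{GO}_4(\C)$ be an Artin representation with multiplier $\omega^{-1}$. Assume that complex conjugation has trace $2\beta$ at $v_1$, with $\beta=\pm1$, and trace $0$ at every other real place.

Consider a $G_k$-stable unordered pair $\dd$ of non-degenerate, mutually orthogonal planes in $\C^4$. It gives three $G_k$-sets: the two planes, their four isotropic lines, and the four isotropic planes spanned by pairs of these lines. Let $F$, $N$ and $\cL$ be the corresponding \'etale algebras. The action of stabilizers on the lines defines a character $\chi_\dd$ of $N$. We call $\dd$ a \emph{splitting} if $F$ is totally real and $\cL$ is a field.

Suppose $F$ is totally real. By the trace conditions, $N/F$ is complex at one place $w$ over $v_1$, and real at the other, where $\chi_\dd$ has sign $\beta$. Over any other real place of $k$, it is either complex at both places, or real at both with opposite signs. If $F$ is a field, then $G_k$ acts on the lines through the dihedral group of order $8$, so $\cL$ is automatically a field. If $F=k\times k$, write $(N,\chi_\dd)=(K,\chi)\times(K',\chi')$ with $K$ complex at $v_1$. Then $\cL=K\otimes K'$ is a field exactly when $K'$ is.

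For a splitting $\dd$ we define $\cR(\pi,\dd)\subset\TT$ as follows.
\begin{itemize}
\item If $F$ is a field, it is the contribution to $\cP_w^{-\beta}(\pi_F,N,\chi_\dd)$ of the algebras of the form $B_0\otimes_kF$.
\item If $F=k\times k$, it is the span of the products
\[
\langle Z(K,\chi),\alpha\rangle\cdot\int_{Z(K',\chi')}\alpha',\qquad \alpha,\alpha'\in\cH(\pi),\quad \Fr_{v_1}\alpha=-\beta\alpha .
\]
Both factors are formed with the same algebra $B_0\supset K,K'$, split at $v_1$.
\end{itemize}
Up to sign, the product displayed is $\langle Z(K,\chi)\times Z(K',\chi'),\alpha\boxtimes\alpha'\rangle$. So the second definition is the first one for $\pi_F=\pi\boxtimes\pi$.

\begin{theorem}\label{thm:transfer}
Let $\dd$ and $\dd'$ be splittings of $\varrho$, with quadratic algebras $k\times k$ and $F'$. Then
\[
\cR(\pi,\dd)+\cR(\pi\otimes\eta_{F'},\dd)=\cR(\pi,\dd').
\]
\end{theorem}

The algebra $F'$ may be split. The proof occupies the rest of this section.

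\subsection{Theta forms on chains}
Let $(V,q)$ be a quaternary quadratic space over $k$. Assume it has signature $(2,2)$ at the places of a non-empty set $\Sigma$, and is positive definite at the other real places. Its discriminant algebra $F$ is totally real, and its even Clifford algebra has the form $B=B_0\otimes F$. Each algebra of this form comes from a unique similarity class of spaces. The group of proper similitudes is
\[
G=\mathrm{GSO}(V)=(B^\times\times\mathbb G_m)/F^\times,\qquad (b,c)\cdot x=c\,bxb^*,
\]
where $*$ is the canonical involution \cite[\S15]{KMRT}. Let $\nu$ be the multiplier, and let $D=\prod_{v\in\Sigma}D_v$, with $D_v$ the space of oriented negative planes in $V_v$. The manifold attached to $G$ is
\[
X=G(k)_+\backslash D\times G(\hat k)/U,
\]
where $+$ means that $\nu$ is totally positive. It has complex dimension $n=2|\Sigma|$, and \S\ref{ss:AJ} applies to it. We write $\cH(\Pi,\omega')^\epsilon$ for the summand on which $B^\times$ acts through $\Pi^B$ and $\mathbb G_m$ through $\omega'$. If $w,w'$ lie over $v\in\Sigma$, then $\Fr_w\Fr_{w'}$ reverses the orientation of the plane at $v$.

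For $x\in V_v$, projection onto the negative plane gives a section of the tautological bundle of $D_v$. Let $s_1,s_2$ be its coordinates in an oriented frame orthonormal for $-q$, and let $\mathrm{eu}$ be the Euler form. Put
\[
\varphi(x)=e^{-4\pi|s|^2}(4\,\nabla s_1\wedge\nabla s_2+\mathrm{eu}),\qquad
\psi(x)=4e^{-4\pi|s|^2}(s_1\nabla s_2-s_2\nabla s_1).
\]
Thus $\varphi(x)$ is the pull-back of the Mathai--Quillen Thom form. Up to normalization, $e^{-2\pi q(x)}\varphi(x)$ is the Kudla--Millson Schwartz form, of weight $2$ \cite{KM1,Br1}. It is closed, and Cartan's formula gives $r\frac{d}{dr}\varphi(rx)=d\psi(rx)$. If $q(x)$ is totally positive, then as $r\to\infty$ the form $\bigwedge_v\varphi(rx_v)$ tends to the current of integration on $D_x=\{z\in D:z\perp x\}$.

Let $\cS$ be the space of $\Qb$-valued Schwartz functions on $\hat V\times\hat k^\times$, with the action $(g\phi)(x,u)=\phi(g^{-1}x,\nu(g)u)$. For $\tau$ in a product of $[k:\Q]$ upper half-planes, put $\mathbf e(m\tau)=\exp(2\pi i\sum_vm_v\tau_v)$. Define an $n$-form on $X$ by
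\[
\Theta(\tau,\phi)_{(z,g)}=\sum_{(x,u)\in V\times k_+^\times}(g\phi)(x,u)\bigwedge_{v\in\Sigma}\varphi\bigl(\sqrt{u_v\im\tau_v}\,x_v\bigr)_{z_v}\ \mathbf e(uq(x)\tau).
\]
As in \cite{YZZ}, the sum is taken modulo a small group of units of finite index, acting by $(x,u)\mapsto(cx,c^{-2}u)$, and is divided by that index. It is then a finite sum of theta series. Hence it has parallel weight $2$ for a congruence subgroup of $\SL_2(k)$, and it is bounded at the cusps, locally uniformly on $X$.

Let $\Psi_v$ be the same sum with $\psi$ in place of $\varphi$ at $v$, and put $\Psi_v=0$ for $v\notin\Sigma$. Then
\begin{equation}\label{eq:dbar}
\frac{\partial\Theta}{\partial\bar\tau_v}=\pm\frac{i}{4\im\tau_v}\,d\Psi_v ,
\end{equation}
with a sign that does not depend on $V$.

Let $\Omega(\phi)$ be the coefficient of $\mathbf e(\tau)$ in the Petersson projection of $\Theta(\cdot,\phi)$ to holomorphic cusp forms. It is a combination of theta lifts of cusp forms of weight $2$. These are the lifts of Shimizu and Doi--Naganuma \cite{Shz,Ro}. They are harmonic, since the infinitesimal character is that of the trivial representation. They are cuspidal, since a weight two representation is never induced from a totally real quadratic extension.

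\begin{lemma}\label{lem:rigid}
Take finitely many spaces $V_i$, functions $\phi_i$ with rational values, and rational chains $C_i$ of middle dimension on the corresponding manifolds. Suppose that $\partial C_i$ avoids the images of all $D_x$ with $q(x)$ totally positive, and that
\[
\sum_i\int_{\partial C_i}\Psi_v(\tau,\phi_i)=0\qquad\text{for all $v$ and $\tau$.}
\]
Then $\sum_i\int_{C_i}\Omega(\phi_i)\in\Q$.
\end{lemma}

\begin{proof}
By \eqref{eq:dbar} and Stokes' theorem, $I(\tau)=\sum_i\int_{C_i}\Theta(\tau,\phi_i)$ is a holomorphic modular form of weight $2$. We compute its coefficient at a totally positive $m$ by letting all $\im\tau_v$ tend to infinity together.

Only finitely many of the relevant $D_x$ with $uq(x)=m$ meet a given compact set, and the total contribution of the others tends to $0$. Since $\Theta$ is closed, we may move $C_i$, keeping its boundary, until its simplices meet these $D_x$ transversally at interior points. The limit is then a sum of intersection numbers with rational weights. So every non-constant coefficient of $I$ is rational.

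The group $\operatorname{Aut}(\C)$ acts on forms of weight $2$ through their coefficients \cite{Sh}. A conjugate of $I$ differs from $I$ by a constant of weight $2$, which must vanish. The action preserves cusp forms and Eisenstein series, so the cuspidal projection of $I$ has rational coefficients as well.
\end{proof}

Applying $\Q$-linear maps $\Qb\to\Q$ gives the same lemma for coefficients in $\Qb$, with the conclusion that the sum vanishes in $\TT$. The case $\partial C=0$ shows that $\Omega(\phi)\in\cH_\Q$ for rational $\phi$. Thus $\Omega$ is a $G(\hat k)$-equivariant map $\cS\to\cH$.

At almost all primes $p$ split in $F$, we have $V_p=(\mathrm M_2(k_p),\det)$ and $\phi_p=\phi_p^0:=\one_{\mathrm M_2(\cO_p)}\otimes\one_{\cO_p^\times}$. Let $\varpi$ be a uniformizer. The spherical Hecke algebra is generated by the centre and by the usual operators $t_1,t_2$ of the two factors $\GL_2$. An integral matrix of rank $2$, $1$ or $0$ modulo $p$ has its image in $0$, $1$ or $1+\Nm p$ sublattices of index $\Nm p$ in $\cO_p^2$, respectively. This gives Eichler's relation
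\begin{equation}\label{eq:eichler}
t_1\phi_p^0(x,u)=t_2\phi_p^0(x,u)=\one_{\cO_p}(uq(x))\,\phi_p^0(x,\varpi u)+\Nm p\cdot\phi_p^0(\varpi^{-1}x,\varpi u).
\end{equation}

Call a sign vector $\epsilon$ \emph{alternating} if $\epsilon_w\epsilon_{w'}=-1$ for the pair of places over each $v\in\Sigma$.

\begin{lemma}\label{lem:image}
The image of $\Omega$ has non-zero components only for alternating $\epsilon$. If $F$ is split, it has them only for representations $\pi\boxtimes\pi$. For every weight two $\pi$ and every alternating $\epsilon$, it projects onto $\cH(\pi_F,\omega\eta_F)^\epsilon$.
\end{lemma}

\begin{proof}
The first claim holds because $\varphi$ changes sign with the orientation of the plane. The second follows from \eqref{eq:eichler} and strong multiplicity one. For the third, we may assume that the summand is non-zero. By irreducibility, it is enough to find $\phi$ and a form $\alpha$ in the dual summand, of sign $-\epsilon$, with $\int_X\Omega(\phi)\wedge\alpha\neq0$. Here we use ordinary complex forms.

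The form $\alpha$ is closed and rapidly decreasing, while $\Theta$ and $\Psi_v$ have moderate growth. So $J(\tau)=\int_X\Theta(\tau,\phi)\wedge\alpha$ is holomorphic by \eqref{eq:dbar}. Let $\im\tau\to\infty$. In the constant term at any cusp only $x=0$ survives. It contributes $0$, as $\alpha$ is orthogonal to invariant forms. Hence $J$ is a cusp form, and its first coefficient is $\int_X\Omega(\phi)\wedge\alpha$.

By the Thom property for bounded forms \cite{KM2}, this coefficient is the integral of $\alpha$ over the cycles $D_x$ with $uq(x)=1$, weighted by $\phi$. By the theorems of Witt and Hasse--Minkowski, two such pairs $(x,u)$ in one $G(\hat k)$-orbit lie in one $G(k)_+$-orbit. So $\phi$ can be chosen to give any translate of the cycle attached to the stabilizer of a single pair. For each presentation $B=B_0\otimes F$, one such stabilizer is $\{(b,\mathrm{nr}(b)^{-1}):b\in B_0^\times\}/k^\times$.

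At $v\in\Sigma$, let $f_2$ be the vector of weight $2$, and $f_{-2}$ its image under $\operatorname{diag}(-1,1)$. On the diagonal, a product of forms of opposite signs restricts to
\[
(f_2\,dz\pm f_{-2}\,d\bar z)\wedge(f_2\,dz\mp f_{-2}\,d\bar z)=\mp(f_2\otimes f_{-2}+f_{-2}\otimes f_2)\,dz\wedge d\bar z .
\]
The $\PGL_2(\R)$-invariant pairing is symmetric, so it does not kill this vector. After replacing $\pi$ by its dual, it remains to show, for some $B_0$, that $\pi_F^B$ has a non-zero period over $B_0^\times$ against $(\omega\eta_F)^{-1}\circ\mathrm{nr}$.

If $F$ is split, this period is the Petersson pairing. Let $F$ be a field, and twist $\pi_F$ by an extension of $(\omega\eta_F)^{-1}$ to $F$. The twist is distinguished by $\GL_2$ over $k$ \cite{HLR}. By \cite{JLa,FlH}, its transfer is distinguished by $B_0^\times$ under the following condition: at no non-split place where $B_0$ ramifies is it a principal series $I(\mu_1,\mu_2)$ with both $\mu_i$ trivial on $k_p^\times$. We may choose $B_0$ ramified at no more than one non-split place, and that place is at our disposal. Take a good inert prime with $a_p(\pi)\ne0$, which exists because $\pi\not\simeq\pi\otimes\eta_F$. There $\mu_1(\varpi)$ is minus the ratio of the Satake parameters of $\pi_p$, which is not $1$.
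\end{proof}

\subsection{Toric cycles}\label{ss:toric}
Let $H/k$ be a quadratic extension that is complex at $v_1$ and real elsewhere. Let $\cL/H$ be a quadratic field extension, with conjugation $x\mapsto\bar x$. Assume that for $v\ne v_1$ the two places of $H$ over $v$ are both split or both complex in $\cL$. Let $\Sigma$ consist of $v_1$ and the places of the first kind. Let $\xi$ be a character of $\cL$ such that $\sigma=\Ind_\cL^H\xi$ is odd at every real place of $H$. For $\lambda\in H_+^\times$, put
\[
V_\lambda=\bigl(\cL,\ \Tr_{H/k}(\lambda x\bar x)\bigr),\qquad T=\{g\in\cL^\times:g\bar g\in k^\times\}\subset\mathrm{GSO}(V_\lambda).
\]
The space $V_\lambda$ has the signatures required above.

At $v_1$, identify $(\cL_{v_1},\lambda x\bar x)$ with $(\C^2,x_1x_2)$. For $|s|<\pi/2$, the negative planes $\{x_2=-c\,\overline{x_1}\}$ with $\arg c=s$ form a curve in $D_{v_1}$, which we orient once and for all. At $v\in\Sigma\smallsetminus\{v_1\}$, the space is a sum of two hyperbolic planes, and we take the surface of sums of negative lines. The product $O_s$ of these sets is an orbit of the identity component of $T(k\otimes\R)$.

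Formula \eqref{eq:Z}, with $(T,\xi,O_s)$ in place of $(K^\times,\chi,O)$, defines a compact $(n-1)$-cycle $Z_s$. For $s=0$, the orbit is a product of one point and of geodesics. The set $D_x$ can meet $O_s$ only if $\arg(\lambda x\bar x)_{v_1}=-s$. So $Z_s$ and its Hecke translates avoid all $D_x$, except for countably many $s$.

For $y=u\lambda x\bar x$ with $u\in\hat k^\times$ and $x\in\hat\cL^\times$, set
\[
a_\phi(y)=\int_{T(\hat k)}\phi(g^{-1}x,\nu(g)u)\,\xi^{-1}(g^{-1}x)\,dg\in\Qb,
\]
using a measure with rational volumes. This depends only on $y$. Set $a_\phi(y)=0$ for the other $y\in\hat H^\times$.

\begin{lemma}\label{lem:unfold}
We have $\int_{Z_s}\Psi_v(\tau,\phi)=0$ for $v\ne v_1$, and
\[
\int_{Z_s}\Psi_{v_1}(\tau,\phi)=c\sum_{y\in H_+^\times}\kappa_s(y_{v_1}\im\tau_{v_1})\,\mathbf e(\Tr_{H/k}(y)\tau)\otimes a_\phi(y).
\]
Here $c\in\Q^\times$ is independent of $\phi$ and $s$, and the function $\kappa_s:\C^\times\to\R$ depends only on $s$.
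\end{lemma}

\begin{proof}
For $v\neq v_1$, the factor of $\Psi_v$ at $v_1$ is a $2$-form, and it vanishes on a curve. For $v=v_1$, the term $x=0$ vanishes. We unfold the other terms, on which $T(k)$ acts freely. The orbit of $(x,u)$, with $y=u\lambda x\bar x$, contributes $\xi_f(x)a_\phi(y)$ times an integral over $O_s$. This integral is a product over $\Sigma$.

At $v_1$ the factor is the integral of $\psi$ over a fixed curve. By invariance under the torus, it depends only on $y_{v_1}\im\tau_{v_1}$. This defines $\kappa_s$.

At another $v\in\Sigma$, the tautological bundle on the orbit is a sum of two flat lines. So each of the two real places of $H$ contributes
\[
\int_{r\in\R}2e^{-4\pi\ell(r)^2}d\ell(r),\qquad \ell(r)=b\,(x_1e^{r}-x_2e^{-r}),\quad b>0,
\]
up to a fixed sign. This equals $\operatorname{sgn}x_1$ if $x_1x_2>0$, and $0$ otherwise. In the first case $\operatorname{sgn}x_1$ is the local value of $\xi$ at $x$, because $\sigma$ is odd. At $v\notin\Sigma$, the element $y$ is positive and $\xi_v=1$. So only $y\in H_+^\times$ contribute, and the signs multiply to $\xi_\infty(x)=\xi_f(x)^{-1}$.

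Every $y$ that occurs does so for the same number of orbits. Finally, $y\in k^\times\lambda\Nm\cL^\times$ if and only if the quaternary form $\Tr_{H/k}(\theta\lambda y^{-1}x\bar x)$ is isotropic, where $\theta\in H^\times$ has trace $0$. By Hasse--Minkowski, this holds for every $y\in H_+^\times$ with $a_\phi(y)\neq0$. Real approximation in $T$ lets us take $u$ totally positive. Hence all these $y$ occur.
\end{proof}

We rescale $Z_s$ so that $c=1$.

\begin{lemma}\label{lem:match}
Let $(\cL,\xi)$ and $(\cL',\xi')$ be two pairs as above with the same $\sigma$. Given $\lambda$ and $\phi$, there are finitely many $\lambda'_j$ and $\phi'_j$ for $\cL'$, and a finite set of primes $S$, such that
\[
a_{t\phi}=\sum_ja_{t\phi_j'}\quad\text{on }H_+^\times
\]
for every spherical Hecke operator $t$ at primes outside $S$ that split in both discriminant algebras.
\end{lemma}

\begin{proof}
We may assume that $\phi$ is factorizable. Let $\mathcal K_p$ be the span of the local functions $a_{\phi_p}$, for all $\lambda_p\in H_p^\times$ and all $\phi_p$. Take $\phi_p=\Phi\otimes\one_Y$, with $Y$ a small neighbourhood of a point. This shows that $\mathcal K_p$ is spanned by the functions
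\[
y\longmapsto\int_{\lambda_px\bar x=y}\Phi(x)\xi^{-1}(x)\,dx,
\]
where $\Phi$ is a Schwartz function on $\cL_p$ and the measure comes from the norm one torus. By the construction of dihedral representations \cite[\S\S1, 3, 4]{JL}, the space $|y|^{1/2}\mathcal K_p\otimes\C$ is the Kirillov model of the representation of $\GL_2(H_p)$ attached to $\sigma_p^\vee$. So $\mathcal K_p$ is the same for both pairs.

At almost all $p$, the value $a_{\phi_p^0}(y)$ is the sum of $\xi^{-1}$ over the integral ideals of $\cL_p$ of norm $(y)$. These numbers are the coefficients of the Euler factors of $\sigma^\vee$, so they too are the same for both pairs.

Suppose also that $p$ splits in both discriminant algebras. By \eqref{eq:eichler}, $t\phi_p^0$ is obtained from $\phi_p^0$ by a fixed combination of three kinds of operators, all commuting with $G(k_p)$. They are multiplication by a function of $uq(x)$, scaling of $u$, and the action of a central element $z$. On $a_{\phi_p}$ they induce multiplication by the same function of $\Tr y$, scaling of $y$, and multiplication by $\xi^{-1}(z)=\det\sigma(z)^{-1}$. Hence $a_{t\phi_p^0}$ is the same for both pairs.

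It follows that $a_{t\phi}=\sum_ja_{t\phi_j}$ on $\hat H^\times$, where the $\phi_j$ are attached to $\cL'$ and to id\`eles $\lambda_j\in\hat H^\times$. The $j$-th term is supported on $\lambda_j\hat k^\times\Nm\hat\cL'^\times$. If this coset misses $H_+^\times$, discard the term. Otherwise choose $\lambda_j'=\lambda_ju_0x_0\bar x_0\in H_+^\times$, and put $\phi_j'(x,u)=\xi'(x_0)^{-1}\phi_j(x_0x,u_0u)$. This gives the same function of $y$. Finally, enlarge $S$ by the primes where some $x_0$ or $u_0$ is not a unit.
\end{proof}

\subsection{Proof of Theorem \ref{thm:transfer}}
\emph{Step 1: the representation $\sigma$.} Write $\C^4=W\otimes W'$, so that $\mathrm{PGO}_4=\PGL_2^2\rtimes\mathbb Z/2$. Let $H$ be the field over which the two factors are preserved. The trace conditions show that $H$ is complex at $v_1$ and real elsewhere. By Tate's theorem, the map $G_H\to\PGL(W)$ lifts to an Artin representation $\sigma$. Its tensor induction to $k$ is $\varrho\otimes\mu$ for some character $\mu$. By the twisting argument of Lemma \ref{lem:basic}(2), we may replace $(\pi,\varrho)$ by $(\pi\otimes\mu^{-1},\varrho\otimes\mu)$, and so assume $\mu=1$. Then $\det\sigma|_k=\omega^{-1}$. At $v\ne v_1$, complex conjugation on $W\otimes W'$ has trace $0$ and multiplier $1$. So $\sigma$ is odd at both places over $v$.

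A splitting determines a pair of lines $l$ in $W$ and a pair of lines $l'$ in $W'$. Its isotropic lines are the $l\otimes l'$, and its isotropic planes are the $l\otimes W'$ and $W\otimes l'$. Thus $\cL$ is a quadratic extension of $H$, and $\sigma=\Ind_\cL^H\xi$, where $\xi$ is the action on $l$. This is the situation of \S\ref{ss:toric}. The discriminant algebra of $V_\lambda$ is the algebra $F$ of the splitting, and
\begin{equation}\label{eq:centre}
\xi|_k=\det\sigma|_k\cdot\eta_F=(\omega\eta_F)^{-1}.
\end{equation}

\emph{Step 2: $Z_0$ is a Darmon cycle.} Define $\mathrm r:N^\times\to T$ by letting the value of $\mathrm r(b)$ at an isotropic plane be the product of the values of $b$ at the two lines in it. The Galois action on $l\otimes l'$ is the transfer of the action on $l$, so class field theory gives $\chi_\dd=\xi\circ\mathrm r$.

Over $\Qb$, the space $V_\lambda$ is a sum of two hyperbolic planes. The tensor product of their even Clifford algebras descends to a copy of $N$ in $B$, and $N^\times$ acts on $V_\lambda$ through $\mathrm r$. Hence $T=(N^\times\times\mathbb G_m)/F^\times$. Up to a rational factor and the involutions $\Fr$, the cycle $Z_0$ is therefore the $\xi$-weighted sum of the central translates of the image of $Z(N,\chi_\dd)$.

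Conversely, let $B=B_0\otimes F\supset N$ occur in the definition of $\cR$, and let $V$ be a corresponding quadratic space. The four weights of $N^\times$ on $V$ form the Galois set of $\cL$. So $V$ is a line over $\cL$, with a form $\Tr(\lambda x\bar x)$. Changing $\lambda$ by $k^\times\Nm\cL^\times$, we may take $\lambda\in H_+^\times$. Thus all the cycles that define $\cR$ arise in this way.

\emph{Step 3: the spaces $\cQ$.} For $\alpha\in\cH$, let $\alpha_\pi$ be its component in the representations that have the Hecke eigenvalues of $\pi\boxtimes\pi$ at almost all primes split in $F'$. For either splitting, let $\cQ$ be the span of $\langle Z_0,\Omega(\phi)_\pi\rangle$ over all $\lambda$ and $\phi$.

The primes of degree one over $k$ have density one in a quadratic extension. So, by Chebotarev's theorem and Lemma \ref{lem:image}, the representations that occur for $\dd$ are the $\pi_1\boxtimes\pi_1$ with $\pi_1\in\{\pi,\pi\otimes\eta_{F'}\}$. For $\dd'$ only $\pi_{F'}$ occurs.

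By \eqref{eq:centre}, $Z_0$ pairs only with the central character $\omega\eta_F$. It pairs with only one alternating sign vector, whose sign at $w$ is $-\beta$. The surjectivity in Lemma \ref{lem:image} and Step 2 now give
\[
\cQ(\dd)=\cR(\pi,\dd)+\cR(\pi\otimes\eta_{F'},\dd),\qquad\cQ(\dd')=\cR(\pi,\dd').
\]

\emph{Step 4: $\cQ(\dd)=\cQ(\dd')$.} Start with $\lambda$ and $\phi$ for either splitting. Take $\lambda_j'$ and $\phi_j'$ for the other from Lemma \ref{lem:match}, with cycles $Z'_{j,s}$, and fix levels. Each system of eigenvalues other than that of $\pi\boxtimes\pi$ differs from it at infinitely many primes split in $F'$. This includes all systems outside the middle degree. So there is an operator $t$, as in that lemma, which on each of our finitely many manifolds acts as $\alpha\mapsto\alpha_\pi$ on $\cH$ and kills the cohomology below the middle degree.

Choose a chain $C_0$ with $\partial C_0=t_*Z_0$. Add to it the image under $t_*$ of the region swept out by the cycles between $Z_0$ and $Z_s$. This gives $C_s$ with $\partial C_s=t_*Z_s$. Define $C_{j,s}'$ in the same way. Lemmas \ref{lem:unfold} and \ref{lem:match} give, for every $v$,
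\[
\int_{\partial C_s}\Psi_v(t\phi)=\int_{Z_s}\Psi_v(t^2\phi)=\sum_j\int_{Z'_{j,s}}\Psi_v(t^2\phi'_j)=\sum_j\int_{\partial C'_{j,s}}\Psi_v(t\phi'_j).
\]
By Lemma \ref{lem:rigid}, the function
\[
s\longmapsto\int_{C_s}\Omega(t\phi)-\sum_j\int_{C'_{j,s}}\Omega(t\phi_j')
\]
takes values in $\Q\otimes\Qb$ outside a countable set. It is continuous, with values in a finite-dimensional real vector space, and its image is countable. So it is constant. At $s=0$ we obtain
\[
\langle Z_0,\Omega(\phi)_\pi\rangle=\sum_j\langle Z_{j,0}',\Omega(\phi_j')_\pi\rangle\quad\text{in }\TT .
\]
Since we could start from either splitting, both inclusions follow. \qed

\section{Almost totally complex points}

\subsection{Changing the quadratic extension}
Let $\Pi$ be a weight two representation with trivial central character over a totally real field $F\ne\Q$. Let $w$ be a real place of $F$. For a quadratic character $\eta$ that is odd at $w$, put
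\[
\cP_w(\Pi,\eta)=\cP_w^+(\Pi,F_\eta,1).
\]
By Lemma \ref{lem:basic}(2),
\begin{equation}\label{eq:minus}
\cP^-_w(\Pi,F_\eta,1)=\cP_w(\Pi\otimes\eta,\eta).
\end{equation}

\begin{proposition}\label{prop:swap}
Let $\eta$ and $\eta'$ be odd at $w$, and suppose that at each real place at least one of them is odd. Assume $\varepsilon(\Pi)\varepsilon(\Pi\otimes\eta)=-1$ and $L(\Pi\otimes\eta')\ne0$. Then
\[
\cP_w(\Pi,\eta)=\begin{cases}\cP_w(\Pi,\eta')&\text{if }L(\Pi\otimes\eta)\ne0,\\0&\text{otherwise.}\end{cases}
\]
\end{proposition}

\begin{proof}
Choose $\eta''$ odd at $w$, with the sign of $\eta\eta'$ at the other real places, and with
\begin{equation}\label{eq:four}
\delta_p(\eta'')=\delta_p(1)\delta_p(\eta)\delta_p(\eta')\qquad\text{for all finite }p .
\end{equation}
This is a condition at finitely many primes. It can be met because a product of three signs equals one of them. By \eqref{eq:sign}, the root numbers of the four twists of $\Pi$ have product $-1$, so $\varepsilon(\Pi\otimes\eta'')=1$. By (N), we may assume $L(\Pi\otimes\eta'')\neq0$ and $\eta''\ne\eta,\eta'$.

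Apply Theorem \ref{thm:transfer} over $k=F$ to $\varrho=1\oplus\eta\oplus\eta'\oplus\eta''$, for which $\beta=-1$. Take
\[
\dd=\{1\oplus\eta,\ \eta'\oplus\eta''\},\qquad\dd'=\{1\oplus\eta',\ \eta\oplus\eta''\}.
\]
By (T) and \eqref{eq:four}, the two planes of each splitting select the same local quaternion algebras. Lemma \ref{lem:basic}(3) then gives $\cR(\Pi,\dd)=\cP_w(\Pi,\eta)$. It also shows that $\cR(\Pi,\dd')$ is $\cP_w(\Pi,\eta')$ if $L(\Pi\otimes\eta)\ne0$, and is $0$ otherwise.
\end{proof}

\begin{proposition}\label{prop:heegner}
Suppose that $\Pi$ is square-integrable at a finite place, and let $A_\Pi/F$ be the associated abelian variety. Assume $\varepsilon(\Pi)=-1$ and $L(\Pi\otimes\eta)\neq0$. Then $\cP_w(\Pi,\eta)$ consists of first coordinates of points of $A_\Pi(F)_\Pi$. It is non-zero if and only if $L'(\Pi)\ne0$.
\end{proposition}

\begin{proof}
By (N) and \eqref{eq:sign}, every quadratic twist of $\Pi$ has a further totally odd twist with non-zero central value. So Proposition \ref{prop:swap} allows us to assume that $\eta$ is totally odd. The same proposition, applied to $\Pi\otimes\eta$, shows that the space \eqref{eq:minus} vanishes, because $L(\Pi)=0$.

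Now $X$ is a Shimura curve over $F$, and $\Fr_w$ is its complex conjugation. The cycle $Z(F_\eta,1)$ is a CM divisor defined over $F_\eta$. Every element of $\cH(\Pi)^+$ is $h^*e^+$ for some $h\in\Hom_F(\operatorname{Jac}X,A_\Pi)\otimes\Qb$. The numbers $\langle Z(F_\eta,1),h^*e^\pm\rangle$ are the coordinates of the corresponding Heegner point in $A_\Pi(F_\eta)_\Pi$. Its second coordinate vanishes, so it lies in $A_\Pi(F)_\Pi$. By the Gross--Zagier formula of \cite{YZZ}, it is non-zero for some $h$ if and only if $L'(\Pi)L(\Pi\otimes\eta)\ne0$.
\end{proof}

\subsection{Algebraicity of ATC points}
Let $F/F_0$ be a quadratic extension of totally real subfields of $\C$, and let $v_1$ be the given place of $F_0$. Let $\pi$ be a weight two representation over $F_0$. Let $K/F_0$ be a quadratic extension that is complex at $v_1$, and let $\chi$ be a character of $K$ with $\chi|_{F_0}=\omega^{-1}$. We assume that
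\begin{equation}\label{eq:ind}
\rho:=\Ind_K^{F_0}\chi\simeq\Ind_F^{F_0}\chi_1
\end{equation}
for a character $\chi_1$ of $F$. Then $\chi_1$ has opposite signs at the two places over $v_1$, and we take it even at the given embedding of $F$.

The representation $\rho$ preserves, with multiplier $\omega^{-1}$, a quadratic form whose isotropic lines are the eigenlines of $G_K$. The eigenlines of $G_F$ are those of complex conjugation, so they are orthogonal and anisotropic. Hence $\chi_1^2=\omega^{-1}\circ\Nm$. Conversely, any character of $F$ with this square induces such an orthogonal plane. Its isotropic lines define a quadratic \'etale algebra and a character of it.

Thus $\Pi=\pi_F\otimes\chi_1$ has trivial central character, and $L(\Pi,s)=L(\pi_K\otimes\chi,s)$. We assume that $\varepsilon(\Pi)=-1$.

\begin{proposition}\label{prop:lift}
Let $w,w'$ be the places of $F$ over $v_1$, in either order. There is a quadratic character $\eta$ of $F$, even at $w'$ and odd at all other real places, such that $L(\Pi\otimes\eta)\neq0$ and
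\[
\cP_{v_1}^{\chi_{1,w}(-1)}(\pi,K,\chi)=\cP_w(\Pi,\eta).
\]
\end{proposition}

\begin{proof}
Let $S$ be a finite set of primes of $F_0$ containing those where $\pi$ or $\rho$ ramifies, and one prime inert in $K$. Take $\eta$ with the stated signs and trivial at all primes over $S$. It is odd at an odd number of places, so $\varepsilon(\Pi\otimes\eta)=1$ by \eqref{eq:sign}. By (N), we may assume $L(\Pi\otimes\eta)\ne0$.

Write $\rho'=\Ind_F^{F_0}(\chi_1\eta)=\Ind_{K'}^{F_0}\chi'$, using the isotropic lines as above. For $p\in S$ we have $(K'_p,\chi_p')\simeq(K_p,\chi_p)$. In particular $K'$ is a field. The representation $\varrho=\rho\oplus\rho'$ satisfies the conditions of \S\ref{ss:statement}, with $\beta=-\chi_{1,w}(-1)$. It has the splittings
\[
\dd=\{\rho,\rho'\},\qquad\dd'=\{\chi_1\oplus\chi_1\eta,\ \chi_1^\iota\oplus(\chi_1\eta)^\iota\}.
\]

In $\dd$, the two planes select the same local algebras, and $L(\pi_{K'}\otimes\chi')=L(\Pi\otimes\eta)\neq0$. So $\cR(\pi,\dd)=\cP_{v_1}^{-\beta}(\pi,K,\chi)$ by Lemma \ref{lem:basic}(3). The same argument applies to $\pi\otimes\eta_F$. It gives the same space by Lemma \ref{lem:basic}(2), because $\chi\cdot\eta_F\circ\Nm$ is the conjugate of $\chi$.

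For $\dd'$, the quadratic algebra is $F$, and $(N,\chi_{\dd'})=(F_\eta,\chi_1\circ\Nm)$. The algebra selected by (T) is split at all finite places, and is ramified exactly at the real places not over $v_1$. So it has the form $B_0\otimes F$. By Lemma \ref{lem:basic}(2), $\cR(\pi,\dd')=\cP_w(\Pi,\eta)$. Theorem \ref{thm:transfer} finishes the proof.
\end{proof}

\begin{theorem}\label{thm:main}
Assume in addition that $\pi_F$ is square-integrable at some finite place, and let $A/F_0$ be attached to $\pi$.
\begin{enumerate}
\item Every Darmon point $P_\chi$ is algebraic. The group $G_F$ acts on $P_\chi+\overline{P_\chi}$ through $\chi_1$, and on $P_\chi-\overline{P_\chi}$ through $\chi_1^\iota$.
\item If $\alpha^+$ and $\alpha^-$ are test vectors, then each of $P_\chi$, $P_\chi+\overline{P_\chi}$ and $P_\chi-\overline{P_\chi}$ is non-zero if and only if $L'(\pi_K\otimes\chi)\ne0$.
\end{enumerate}
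\end{theorem}

\begin{proof}
Both $A$ and $A_\Pi$ exist, as factors of Jacobians of Shimura curves. Embed $F$ in $\C$ by either place $w$ over $v_1$, and put $\epsilon=\chi_{1,w}(-1)$. The point $P_\chi+\epsilon\overline{P_\chi}$ has $e^{-\epsilon}$-coordinate $0$. Its $e^\epsilon$-coordinate lies in $\cP_{v_1}^\epsilon(\pi,K,\chi)$, and spans this space if $\alpha^\epsilon$ is a test vector. By Propositions \ref{prop:lift} and \ref{prop:heegner}, the space is non-zero exactly when $L'(\Pi)\ne0$. This proves (2). The same propositions show that the coordinate is the first coordinate of some $Q\in A_\Pi(F)_\Pi$.

The Galois representation of $\Pi$ is the twist by $\chi_1$ of that of $\pi_F$. By Faltings' isogeny theorem, there is $h\in\Hom_{\Qb}(A_\Pi,A)\otimes\Qb$ that induces an isomorphism between the two eigenplanes of $H^1$, and on which $G_F$ acts through $\chi_1$. In particular $\bar h=\epsilon h$. We can therefore scale $h$ so that $h^*e^\epsilon$ is the class $e^+$ of $A_\Pi$, and then $h^*e^{-\epsilon}$ is a multiple of $e^-$. Comparing coordinates gives $P_\chi+\epsilon\overline{P_\chi}=h(Q)$. The two choices of $w$ give (1).
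\end{proof}

\begin{remark}
Condition \eqref{eq:ind} covers every irreducible $\rho$ that becomes reducible over some totally real field. Indeed, all complex conjugations then lie in one torus of $\PGL_2(\C)$, which contains a single involution. The reflection given by $v_1$ is therefore central in the dihedral projective image of $\rho$. So that image has order $4$, and the fixed field of the reflection is the required $F$.
\end{remark}

\begin{proof}[Proof of Theorem A]
Let $\pi$ be the representation attached to $A$, so that $\pi_F$ corresponds to $E$ and $\omega\in\{1,\eta_F\}$. If $E$ descends to $F_0$ up to isogeny, we take for $A$ an elliptic factor of $\operatorname{Res}_{F/F_0}E$. Embed $F$ so that $M=F(\sqrt a)$ is real, and take $\chi_1=\chi_M$.

If $\omega=\eta_F$, the isotropic lines give $K=F_0(\sqrt{aa^\iota})$ and the quadratic character $\chi_L$ of \cite{GRZ}. If $\omega=1$ and $F=F_0(\sqrt d)$, they give $K=F_0(\sqrt{daa^\iota})$ and a ring class character of order four. In both cases $K$ is ATR.

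Theorem \ref{thm:main} shows that $P_{A,M}$ lies in $A(M)_\pi$ and gives the criterion. In the case of \cite{GRZ}, the point is defined in $A(\C)\otimes\Q$, and both conclusions descend to that space because $\Qb/\Q_\pi$ is a field extension. The last assertion holds because $A$ is $F$-isogenous to a power of $E$.
\end{proof}

\subsection{Comparison with G\"artner's points}
We keep $E$, $A$, $M$, $K$ and $\chi$ as in the last proof, and no longer assume (JL). Let $w$ be the given place of $F$, and $w'$ its conjugate. The point $P_M^{\mathrm{Gar}}$ is the Darmon point attached to $(\pi_F,M,1)$, the place $w'$ and a pair of test vectors. It lies in $E^\iota(\C)\otimes\Qb$.

\begin{proof}[Proof of Theorem B]
We have $\varepsilon(\pi_F)=1$, and $\varepsilon(\Pi)=-1$ for $\Pi=\pi_F\otimes\chi_M$. The first coordinate of $P_M^{\mathrm{Gar}}$ lies in $\cP_{w'}(\pi_F,\chi_M)$. Since $[F:\Q]$ is even, \eqref{eq:sign} and (N) give a totally odd twist of $\pi_F$ with non-zero central value. As $L(\Pi)=0$, Proposition \ref{prop:swap} shows that this coordinate vanishes.

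By \eqref{eq:minus}, the second coordinate spans $\cP_{w'}(\Pi,\chi_M)$. Since $[F:\Q]\ge4$, there is a quadratic character $\eta'$ that is odd exactly at $w$, $w'$ and one more real place, and is trivial at the primes where $\Pi$ ramifies. By \eqref{eq:sign} and (N), we may assume $L(\Pi\otimes\eta')\ne0$. If $L(E/F,1)=0$, Proposition \ref{prop:swap} gives $\cP_{w'}(\Pi,\chi_M)=0$, and so $P_M^{\mathrm{Gar}}=0$.

Otherwise, let $\eta$ be given by Proposition \ref{prop:lift} at the place $w'$. Two applications of Proposition \ref{prop:swap} yield
\[
\cP_{w'}(\Pi,\chi_M)=\cP_{w'}(\Pi,\eta')=\cP_{w'}(\Pi,\eta)=\cP_{v_1}^-(\pi,K,\chi).
\]
Thus $P_M^{\mathrm{Gar}}$ and $P_\chi-\overline{P_\chi}$ have the same coordinates up to a factor in $\Qb^\times$. An element of $\Hom_F(A,E^\iota)\otimes\Qb$ that identifies the eigenplanes of $H^1$, suitably scaled, carries the second point to the first.
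\end{proof}

\begin{corollary}\label{cor:gar}
In the setting of Theorem B, assume Darmon's conjecture for the single character $\chi$: the point $P_\chi$ is algebraic, $G_K$ acts on it through $\chi$ or its conjugate, and $P_\chi\ne0$ if and only if $L'(\pi_K\otimes\chi)\neq0$. Then $P_M^{\mathrm{Gar}}$ comes from $E(M)\otimes\Qb$, and it is non-zero if and only if $L'(E/M,1)\neq0$. Moreover, it is a multiple of every non-zero projection $P_M$ of $P_{A,M}$.
\end{corollary}

\begin{proof}
If $P_\chi=0$, everything follows from Theorem B. Otherwise $P_\chi$ and $\overline{P_\chi}$ span a copy of $\rho$. The points $P_\chi\pm\overline{P_\chi}$ are non-zero and span its two $G_F$-eigenlines. Theorem B now gives the non-vanishing criterion.

Let $g\in G_{F_0}$ induce an embedding of $M$ over $w'$. It exchanges the two eigenlines. So $g^{-1}P_M^{\mathrm{Gar}}$ is the image of $P_{A,M}$ under an element of $\Hom_F(A,E)\otimes\Qb$, and it lies in $E(M)\otimes\Qb$.

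Both this point and $P_M$ have second coordinate $0$. Their first coordinates lie in the line $\cP^+_{v_1}(\pi,K,\chi)$, which is the same for $\pi$ and for its only possible conjugate $\pi\otimes\eta_F$. Hence the two points are proportional.
\end{proof}

\end{document}
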